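\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\Vol{{\rm Vol}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}

\begin{document}

\title{On Sharp Linear Bounds for Symplectic Capacities of Symmetric Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em {\bf Abstract:} Let $K\subset\R^{2n}$ be a centrally symmetric convex body, and let $\|J\|_K$ be the norm of the standard complex structure as an operator from $K^\circ$ to $K$. We prove that every symplectic capacity $c$ satisfies
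$$\frac{2}{\|J\|_K}\le c(K)\le\frac{4}{\|J\|_K},$$
and that neither constant can be improved independently of the dimension. The new part is the lower bound for the Gromov width. It shows that all capacities agree up to a factor $2$ on symmetric convex bodies, and that every symplectically self-polar body contains symplectic balls of all capacities below $2$. It follows from a stronger statement: every linear symplectic reduction of a product $T\times T^\circ$, with $T$ symmetric, contains symplectic balls of all capacities below $4$.}

\section{Introduction and Main results}

The symplectic size of a set can be measured from the outside, by the thinnest cylinder into which it can be moved, or from the inside, by the largest ball which can be moved into it. For convex bodies, linear maps give good dimension-free information on the first quantity. They fail for the second, since the largest ball is in general embedded in a strongly non-linear way. The purpose of this paper is to show that for centrally symmetric bodies one linear invariant nevertheless governs both, and to find the best constants in this comparison.

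We work in $\R^{2n}$ with coordinates $(q,p)$, the form $\omega=\sum dq_j\wedge dp_j$ and the complex structure $J(q,p)=(-p,q)$. Thus $\omega(v,w)=\langle Jv,w\rangle$.

\begin{definition}
A symplectic capacity is a function $c$, from subsets of $\R^{2n}$ to $[0,\infty]$, such that
\begin{enumerate}
\item[(P1)] $c$ is monotone under inclusion;
\item[(P2)] $c(\psi U)=|\alpha|\,c(U)$ for every diffeomorphism $\psi$ with $\psi^*\omega=\alpha\omega$;
\item[(P3)] the ball $B^{2n}(r)$ and the cylinder $B^2(r)\times\C^{n-1}$ have capacity $\pi r^2$.
\end{enumerate}
The Gromov width $c_B(U)$ is the supremum of the capacities of the balls which a symplectomorphism maps into $U$. The cylindrical capacity $c^Z(U)$ is the infimum of the capacities of the cylinders into which a symplectomorphism maps $U$.
\end{definition}

Every capacity lies between $c_B$ and $c^Z$. Viterbo~\cite{V} conjectured that
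\begin{equation}\label{viterbo}
c(K)\le\gamma\,\big(n!\,\Vol(K)\big)^{1/n}
\end{equation}
holds with $\gamma=1$ for all capacities and all convex bodies, and proved it with $\gamma$ of order $n$. Artstein-Avidan and Ostrover~\cite{AO} lowered this to order $\log^2n$, and together with Milman~\cite{AMO} to a universal constant. The value $\gamma=1$ was refuted by Haim-Kislev and Ostrover~\cite{HO} with a non-symmetric body. For symmetric bodies it implies Mahler's conjecture~\cite{AKO}.

Inequality~(\ref{viterbo}) is trivial for $c_B$, because symplectic maps preserve volume. Behind these results there is therefore a stronger question, see~\cite{GO}.

\begin{question}\label{question}
Is there a universal constant $A$ such that $c^Z(K)\le A\,c_B(K)$ for all convex bodies $K$ in all dimensions?
\end{question}

For symmetric bodies John's theorem gives $A=2n$. A dimension-free bound is known for some capacities. For $K=-K$ put
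$$\|J\|_K=\max\{\omega(a,b): a,b\in K^\circ\}=\min\{t>0: JK^\circ\subset tK\}.$$

\begin{theorem}[Gluskin--Ostrover~\cite{GO}]
For every centrally symmetric convex body $K$, the Ekeland--Hofer--Zehnder capacity satisfies
$$\frac1{\|J\|_K}\le c_{EHZ}(K)\le c^Z(K)\le\frac4{\|J\|_K}.$$
\end{theorem}

Akopyan and Karasev~\cite{AK} raised the constant $1$ to $2+1/n$. These lower bounds concern closed characteristics, and do not produce an embedded ball. A recent preprint of OpenAI~\cite{OA} proves that $c_B(T\times T^\circ)=4$ for every symmetric convex body $T$, and hence proves the symmetric Mahler conjecture. Tang and Zhang~\cite{TZ} deduced that all capacities agree on symmetric Lagrangian products. Our main result needs no product structure.

\begin{theorem}\label{main}
For every $n$, every centrally symmetric convex body $K\subset\R^{2n}$ and every symplectic capacity $c$,
$$\frac2{\|J\|_K}\le c(K)\le\frac4{\|J\|_K}.$$
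The constant $4$ is attained by every capacity in every dimension. The constant $2$ cannot be replaced by any larger constant independent of $n$.
\end{theorem}

This answers Question~\ref{question} for symmetric bodies.

\begin{corollary}\label{two}
Every centrally symmetric convex body satisfies $c^Z(K)\le 2\,c_B(K)$.
\end{corollary}

Theorem~\ref{main} follows from a statement about symplectic reduction. Let $C\subset\R^{2d}$ be a coisotropic linear subspace, which means that it contains its $\omega$-orthogonal complement $C^\omega$. The quotient $C/C^\omega$ is a symplectic vector space. Write $\varpi:C\to C/C^\omega$ for the projection. The \emph{reduction} of a set $U\subset\R^{2d}$ is $\varpi(C\cap U)$. We always assume that $C/C^\omega\ne0$.

\begin{theorem}\label{reduction}
Let $T\subset\R^d$ be a centrally symmetric convex body and let $C\subset\R^d_q\times\R^d_p$ be any coisotropic linear subspace. Then every ball of capacity less than $4$ embeds symplectically into $\varpi\big(C\cap(T\times T^\circ)\big)$.
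\end{theorem}

The case $C=\R^{2d}$ is the theorem of~\cite{OA}, which we do not use. The point of Theorem~\ref{reduction} is that the equations of $C$ may mix positions and momenta. The reduction is then in general not a Lagrangian product, and this is what allows us to reach arbitrary symmetric bodies.

\medskip
\noindent{\bf What is not proved:} We do not settle Question~\ref{question} for non-symmetric bodies, where our bound depends on the asymmetry (Corollary~\ref{asym}). Nor do we settle Viterbo's conjecture for symmetric bodies. The constants in Theorem~\ref{main} are optimal, but we make no such claim for the factor $2$ in Corollary~\ref{two}.

\medskip
\noindent{\bf The method and its sources:} The plan of filling the product of a cube and a cross-polytope by a convex symplectic ball, and then reducing this ball, is due to Karasev~\cite{K}. He carried it out for volume and for a single equation. The shadow of a non-convex symplectic ball can have arbitrarily small volume~\cite{AM}, so convexity has to enter. Our starting point was the use of functions on the unit disc in~\cite{OA}, which we read as Fourier analysis along the orbits of a circle action.

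We replace the equations of $C$ by their first Fourier coefficients along these orbits. The new equations cut out an invariant submanifold, which is a ball. We then change the time parameter on the orbits by projective transformations, until all the weight sits at one instant. This deforms the submanifold into a cross-section of the reduction, and we show that the energy can only decrease along the way. Convexity is used through the positivity of Clarke's dual action form (see~\cite{E}), localized in the manner of the IMS formula for Schr\"odinger operators.

\medskip
\noindent{\bf Notations:} The unit balls of $\ell_\infty^N$ and $\ell_1^N$ are $B_\infty^N$ and $B_1^N$. The Hamiltonian vector field of $f$ is $X_f=J\nabla f$, so that $df(v)=\omega(v,X_f)$, and
$$\{f,g\}=\omega(X_f,X_g)=dg(X_f).$$
We extend $\langle\cdot,\cdot\rangle$ and $\omega$ complex bilinearly. For a complex vector $v$ we put
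$$\kappa(v)=i\,\omega(v,\bar v)=2\,\omega(\Re v,\Im v).$$
We use without comment that a symplectic embedding of a ball into $\R^{2n}$ agrees on any smaller ball with a global symplectomorphism~\cite{MS}.

\medskip
\noindent{\bf Structure of the paper:} Section~\ref{examples} contains the upper bound, the extremal examples, and the oscillator on which the construction is based. Section~\ref{estimates} proves the key positivity estimate. Theorems~\ref{reduction} and~\ref{main} are proved in Section~\ref{proofs}, and Section~\ref{special} draws consequences for particular classes of bodies.

\section{Some Concrete Examples}\label{examples}

\subsection{Rectangles and the cube}

The upper bound is the argument of~\cite{GO}. Let $K$ be any convex body, let $w=\|J\|_{K-K}$, and choose $a,b\in(K-K)^\circ$ with $\omega(a,b)=w$. The functions $\langle a,\cdot\rangle$ and $\langle b,\cdot\rangle/w$ have Poisson bracket $1$, so they belong to a system of linear symplectic coordinates. They map $K$ into a rectangle with sides $1$ and $1/w$. An area-preserving diffeomorphism of the plane moves this rectangle into a disc of slightly larger area. Hence
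\begin{equation}\label{upper}
c^Z(K)\le\frac1{\|J\|_{K-K}}.
\end{equation}
If $K=-K$, then $K-K=2K$ and the right side equals $4/\|J\|_K$.

The cube $[-1,1]^{2n}$ has $\|J\|=1$. It contains a symplectic image of the product of $n$ discs of any area less than $4$. So all its capacities equal $4$.

\subsection{The $\ell_2$-sum of the cube and the cross-polytope}\label{sharp}

Following~\cite{BK}, let $K_n=\{\|q\|_\infty^2+\|p\|_1^2\le1\}\subset\R^{2n}$. Its polar is $\{\|q\|_1^2+\|p\|_\infty^2\le1\}$. Thus $JK_n^\circ=K_n$ and $\|J\|_{K_n}=1$. The formula for the volume of an $\ell_2$-sum gives
$$n!\,\Vol(K_n)=4^n\,\frac{\Gamma(\frac n2+1)^2}{\Gamma(n+1)}=4^n(n+1)\int_0^1\big(s(1-s)\big)^{n/2}ds\le(n+1)2^n.$$
Therefore $c_B(K_n)\le2(n+1)^{1/n}$, which tends to $2$.

\subsection{An isochronous oscillator}\label{osc}

We need a smooth convex symplectic ball which almost fills a product of a cube and a cross-polytope. Such balls were constructed in~\cite{K}. Here is an explicit one. Let $\rho=\sqrt\pi/2$ and
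$$q(x)=\int_0^xe^{-s^2}ds,\qquad p(y)=\int_0^y\big(e^{-s^2}+2s\,q(s)\big)ds.$$
The map $(x,y)\mapsto(q(x),p(y))$ is a diffeomorphism of $\R^2$ onto the strip $\Sigma=(-\rho,\rho)\times\R$. Define $h$ on $\Sigma$ by $h(q(x),p(y))=(x^2+y^2)/2$.

\begin{lemma}\label{block}
The function $h$ is smooth and even, and its sublevel sets are compact. Its Hessian is positive definite, and equals the identity at $0$. Its Hamiltonian flow at time $\pi$ is $-{\rm id}$. Finally, $|p|\le\rho(1+2h)$ on $\Sigma$.
\end{lemma}

\begin{proof}
The first sentence is clear. Since $p''(y)=2q(y)$, we find that $h_{qp}=0$ and
$$h_{qq}=(1+2x^2)e^{2x^2},\qquad h_{pp}=\frac{p'(y)-yp''(y)}{p'(y)^3}=\frac{e^{-y^2}}{p'(y)^3}.$$
This proves the second sentence. For $s>0$ we have $\int e^{-sx^2}q'(x)\,dx=\sqrt{\pi/(s+1)}$, and an integration by parts gives
$$\int e^{-sy^2}p'(y)\,dy=\Big(1+\frac1s\Big)\sqrt{\frac{\pi}{s+1}}.$$
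Thus $\int_\Sigma e^{-2sh}\,dq\,dp=\pi/s$. By uniqueness of the Laplace transform, $\{h\le E\}$ has area $2\pi E$. The period of a level curve is the derivative of this area, so every non-constant orbit has minimal period $2\pi$. The involution $-{\rm id}$ commutes with the flow and acts freely on each such orbit, so it is the shift by $\pi$. The last claim follows from $|q|<\rho$, which gives $|p(y)|\le\rho+\rho y^2$.
\end{proof}

From now on $H$ denotes the function $\sum_{j=1}^Nh(q_j,p_j)$ on the convex domain $\Sigma^N\subset\R^{2N}$, and $\varphi^t$ denotes its flow. Then $\varphi^{t+\pi}=-\varphi^t$, the sublevel sets of $H$ are compact, and
\begin{equation}\label{inclusion}
\{H<E\}\subset\rho B_\infty^N\times\rho(N+2E)B_1^N.
\end{equation}

\section{First estimates}\label{estimates}

Fix a coisotropic subspace $C\subset\R^{2N}$ of codimension $m=N-n$, where $n\ge1$. Write $C=\{g=0\}$, with
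$$g(z)=\big(\langle a_1,z\rangle,\dots,\langle a_m,z\rangle\big).$$
The vectors $a_l$ are linearly independent and satisfy $\omega(a_k,a_l)=0$, and the vectors $Ja_l$ span $C^\omega$.

For $0<\sigma\le1$ let $t_\sigma:\R\to\R$ be the increasing diffeomorphism with
$$\tan t_\sigma(\alpha)=\sigma\tan\alpha,\qquad t_\sigma(0)=0.$$
It satisfies $t_\sigma(\alpha+\pi)=t_\sigma(\alpha)+\pi$. Define $G_\sigma:\Sigma^N\to\C^m$ by
\begin{equation}\label{G}
G_\sigma(z)=\int_0^\pi g\big(\varphi^{t_\sigma(\alpha)}z\big)\,e^{-i\alpha}\,d\alpha .
\end{equation}
The integrand is $\pi$-periodic. The two propositions of this section contain all that we need to know about $G_\sigma$.

\begin{proposition}\label{positive}
Let $0\ne\xi\in\C^m$ and $f=\langle\xi,G_\sigma\rangle$. Then $\{\Re f,\Im f\}>0$ at every point of $\Sigma^N$.
\end{proposition}

\begin{proposition}\label{holomorphic}
At every zero of $G_\sigma$ we have
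$$dG_\sigma(X_H)=-i(1-\sigma^2)\,\partial_\sigma G_\sigma.$$
\end{proposition}

The first of them rests on an inequality for linear systems in the plane.

\begin{lemma}\label{fourier}
Let $M(\alpha)$ be a smooth $\pi$-periodic family of positive definite symmetric $2\times2$ matrices. Suppose that every non-zero real solution of $Jy'=My$ satisfies $y(\pi)=-y(0)$, and turns clockwise by exactly $\pi$ on $[0,\pi]$. Then every non-zero complex solution satisfies
$$\kappa\Big(\int_0^\pi y(\alpha)e^{-i\alpha}d\alpha\Big)>4\,\kappa(y(0)).$$
\end{lemma}

\begin{proof}
Let $D=J\,d/d\alpha$, acting on $\C^2$-valued functions with $v(\alpha+\pi)=-v(\alpha)$. It is self-adjoint and has a compact inverse. So $\mathcal K=D^{-1}M$ is compact and self-adjoint for the inner product
$$(v,w)=\frac1\pi\int_0^\pi\langle Mv,\bar w\rangle\,d\alpha.$$

We claim that $\mathcal K$ has no eigenvalue greater than $1$. Otherwise the equation $Jv'=\lambda Mv$ would have a non-zero real solution with $v(\pi)=-v(0)$, for some $0<\lambda<1$. The clockwise angular speed of $v$ is $\lambda\langle Mv,v\rangle/|v|^2$. Comparing this scalar equation for the angle with the one for $\lambda=1$, we see that $v$ turns by an angle strictly between $0$ and $\pi$. This is a contradiction. Hence
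$$Q(v):=(v,v)-(\mathcal Kv,v)\ge0,$$
with equality only if $Dv=Mv$.

Write $y=\sum_{k\ \rm odd}y_ke^{ik\alpha}$ and $\kappa_k=\kappa(y_k)=\langle iJy_k,\bar y_k\rangle$. These numbers decrease rapidly. The flow is symplectic, so $\kappa(y(\alpha))$ is constant. Averaging it over $\alpha$ gives
\begin{equation}\label{sum}
\kappa(y(0))=\sum_k\kappa_k.
\end{equation}
For an integer $j\ne0$ let $v_j=e^{2ij\alpha}y$. Since $My=Dy$, we have
$$Mv_j=\sum_kikJy_k\,e^{i(k+2j)\alpha},\qquad \mathcal Kv_j=\sum_k\frac k{k+2j}\,y_k\,e^{i(k+2j)\alpha}.$$
It follows that
$$Q(v_j)=\sum_k\Big(k-\frac{k^2}{k+2j}\Big)\kappa_k=\sum_k\frac{2jk}{k+2j}\,\kappa_k.$$
Moreover $Q(v_j)>0$, because $Dv_j-Mv_j=2ijJv_j\ne0$.

For odd $k$, the series $\sum_{j\in\Z}\frac1{(2j+1)(2j+k)}$ equals $\pi^2/4$ if $k=1$, and telescopes to $0$ otherwise. By the Cauchy--Schwarz inequality, the sum of the absolute values of its terms is at most $\pi^2/4$. Its term with $j=0$ is $1/k$. Since $2j(2j+1)>0$ for all $j\ne0$, we obtain
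$$0<\sum_{j\ne0}\frac{Q(v_j)}{2j(2j+1)}=\sum_kk\,\kappa_k\sum_{j\ne0}\frac1{(2j+1)(2j+k)}=\frac{\pi^2}4\kappa_1-\sum_k\kappa_k.$$
The integral in the statement is $\pi y_1$, so (\ref{sum}) completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{positive}}]
Put $a=\sum\xi_la_l$. Then $a\ne0$, and $\kappa(Ja)=\kappa(a)=0$ because the $a_l$ span an isotropic subspace. Fix $z$, and let $W(\alpha)=D\varphi^{t_\sigma(\alpha)}(z)$. Since $JW^T=W^{-1}J$,
$$X_f(z)=\int_0^\pi y(\alpha)e^{-i\alpha}d\alpha,\qquad\text{where }\ y(\alpha)=W(\alpha)^{-1}Ja.$$
The linearized equation is $W'=t_\sigma'\,J\,D^2H\,W$, with the Hessian taken along the orbit. It gives
$$Jy'=My,\qquad M=t_\sigma'\,W^T(D^2H)\,W.$$
The matrix $M$ is positive definite and $\pi$-periodic. Both $W$ and $M$ are block diagonal, with one block for each plane $(q_j,p_j)$.

Since $W(\pi)=-I$, each non-zero real solution of a block turns by an odd multiple of $\pi$. This multiple depends continuously on the initial vector and on $(q_j,p_j)\in\Sigma$, so it is constant. At $(q_j,p_j)=0$ the block of $W^{-1}$ is the clockwise rotation by $t_\sigma(\alpha)$. So the total angle is always $\pi$, and Lemma~\ref{fourier} applies to every block. At least one block of $y$ is non-zero. Summing over the blocks we get
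$$2\{\Re f,\Im f\}=\kappa(X_f)>4\,\kappa(Ja)=0.\qedhere$$
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{holomorphic}}]
Let $u(\alpha)=g(\varphi^{t_\sigma(\alpha)}z)$ and $u_k=\int_0^\pi u\,e^{-ik\alpha}d\alpha$ for odd $k$. Then $\int_0^\pi u'e^{-ik\alpha}d\alpha=iku_k$. If $G_\sigma(z)=0$ then $u_1=0$, and also $u_{-1}=0$ because $u$ is real. From the definition of $t_\sigma$,
$$\frac1{t_\sigma'}=\frac{(1+\sigma^2)+(1-\sigma^2)\cos2\alpha}{2\sigma},\qquad\frac{\partial_\sigma t_\sigma}{t_\sigma'}=\frac{\sin2\alpha}{2\sigma}.$$
Therefore
\begin{align*}
dG_\sigma(X_H)&=\int_0^\pi\frac{u'}{t_\sigma'}\,e^{-i\alpha}d\alpha=\frac{1-\sigma^2}{4\sigma}\,3i\,u_3,\\
\partial_\sigma G_\sigma&=\int_0^\pi\frac{u'\,\partial_\sigma t_\sigma}{t_\sigma'}\,e^{-i\alpha}d\alpha=-\frac3{4\sigma}\,u_3.\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorems~\ref{reduction} and~\ref{main}}\label{proofs}

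Both theorems follow from the next proposition, in which $C$ and $H$ are as in Section~\ref{estimates}.

\begin{proposition}\label{key}
For every $E>0$, the $2n$-dimensional open ball of capacity $2\pi E$ embeds symplectically into $\varpi\big(C\cap\{H<E+1\}\big)$.
\end{proposition}

We first derive the theorems, and prove the proposition afterwards.

\begin{proof}[{\bf Proof of Theorem~\ref{reduction}}]
Suppose first that $T=B_\infty^N$. The map $R(q,p)=(\rho q,\rho(N+2E+2)p)$ multiplies $\omega$ by $\frac\pi4(N+2E+2)$. By (\ref{inclusion}), the set $R(B_\infty^N\times B_1^N)$ contains $\{H<E+1\}$. Apply Proposition~\ref{key} to the coisotropic subspace $RC$, and transfer the result back by $R^{-1}$. We find in $\varpi(C\cap(B_\infty^N\times B_1^N))$ a symplectic ball of capacity
$$\frac{8E}{N+2E+2}.$$
This tends to $4$ as $E\to\infty$.

For general $T$ and $\eps>0$, choose an injective linear map $A:\R^d\to\R^N$ such that $T_1=A^{-1}(B_\infty^N)$ satisfies $T_1\subset T\subset(1+\eps)T_1$. Then $T_1^\circ=A^TB_1^N\subset(1+\eps)T^\circ$. On the subspace $C_1=A\R^d\times\R^N$ define
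$$\varpi_1(AQ,p)=(Q,A^Tp).$$
This is a linear surjection onto $\R^{2d}$. It pulls the symplectic form back to $\omega|_{C_1}$, and it maps $C_1\cap(B_\infty^N\times B_1^N)$ onto $T_1\times T_1^\circ$.

Let $\dim C=d+n$ and $C'=\varpi_1^{-1}(C)$. Then $\dim C'=N+n$, and $\omega|_{C'}$ has rank $2n$. Hence $C'$ is coisotropic, and $\varpi\circ\varpi_1$ identifies its symplectic quotient with $C/C^\omega$. By the first case, every ball of capacity less than $4$ embeds into
$$\varpi\big(C\cap(T_1\times T_1^\circ)\big)\subset(1+\eps)\,\varpi\big(C\cap(T\times T^\circ)\big).$$
As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
The upper bound and the optimality of both constants were shown in Section~\ref{examples}. For the lower bound, rescale $K$ so that $\|J\|_K=1$, that is, $JK^\circ\subset K$. Equip $\R^{2n}_Q\times\R^{2n}_P$ with the form $\Omega=\sum_{i=1}^{2n}dQ_i\wedge dP_i$, and introduce the coordinates
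$$x=\tfrac12(Q+JP),\qquad x^-=\tfrac12(Q-JP).$$
Expanding, we find for any two vectors that
$$\omega(x_1,x_2)-\omega(x_1^-,x_2^-)=\tfrac12\big(\langle Q_1,P_2\rangle-\langle P_1,Q_2\rangle\big).$$
So in these coordinates $\Omega=2\omega\oplus(-2\omega)$.

Choose a Lagrangian subspace $L\subset\R^{2n}$. Then $C=\{x^-\in L\}$ is coisotropic, and $x$ identifies its symplectic quotient with $(\R^{2n},2\omega)$. The reduction of $K\times K^\circ$ is contained in $\frac12(K+JK^\circ)\subset K$. By Theorem~\ref{reduction}, every ball of capacity less than $4$ embeds into $(K,2\omega)$. Thus $c_B(K)\ge2$.
\end{proof}

It remains to prove Proposition~\ref{key}. We use the following standard form of symplectic parallel transport.

\begin{lemma}\label{transport}
Let $F_s=(F_s^1,\dots,F_s^{2m})$ be a smooth family of maps from an open subset of $\R^{2N}$ to $\R^{2m}$. Assume that the matrices $(\{F_s^k,F_s^l\})$ are invertible. Then the zero sets of the $F_s$ are symplectic submanifolds. There is a unique vector field $v_s$ in the pointwise span of the $X_{F_s^k}$ such that
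$$dF_s(v_s)=-\partial_sF_s.$$
Wherever its flow is defined, it maps these zero sets symplectically into one another.
\end{lemma}

\begin{proof}
The first two assertions are linear algebra. The field $\partial_s+v_s$ is tangent to the manifold $\{(s,z):F_s(z)=0\}$. Its contraction with the pull-back of $\omega$ vanishes on each slice $s={\rm const}$, because $v_s$ is $\omega$-orthogonal to that slice. By Cartan's formula, the flow preserves the restrictions of $\omega$ to the slices.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{key}}]
Let $S_\sigma=\{G_\sigma=0\}$. For $\xi\in\C^m$ and $f=\langle\xi,G_\sigma\rangle$ we have
\begin{equation}\label{tame}
\Im\big\langle\xi,\,dG_\sigma(X_{\Re f})\big\rangle=\{\Re f,\Im f\}.
\end{equation}
By Proposition~\ref{positive}, the real-linear map $\xi\mapsto dG_\sigma(X_{\Re f})$ is therefore injective at every point. So the $2m$ real components of $G_\sigma$ have an invertible matrix of Poisson brackets, and Lemma~\ref{transport} applies. Each $S_\sigma$ is a symplectic submanifold of dimension $2n$, closed in $\Sigma^N$ and containing $0$.

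\medskip
\noindent{\em Step 1: a ball in $S_1$.} The argument in this step is well known, compare~\cite{KT}. Since $t_1(\alpha)=\alpha$, we have $G_1\circ\varphi^t=e^{it}G_1$. So $S_1$ is invariant under the circle action $\varphi^t$. The linearized action at $0$ is $e^{Jt}$. By the equivariant Darboux theorem there is a symplectic chart $\psi$, from a small ball in $\R^{2n}$ onto a neighborhood of $0$ in $S_1$, with $H(\psi(x))=|x|^2/2$. Since $H$ is proper and vanishes only at $0$, this neighborhood contains a sublevel set $S_1\cap\{H<\delta\}$.

Average a primitive of $\omega|_{S_1}$ over the circle, to get an invariant primitive $\lambda$. In the chart, $\lambda$ differs from the radial primitive by $d\beta$, with $\beta$ invariant. Subtract from $\lambda$ the differential of $\chi(H)\beta$, where $\chi$ equals $1$ near $0$ and vanishes beyond $\delta/2$. Now $\lambda$ is invariant, and radial near $0$. Invariance gives $d(\lambda(X_H))=dH$. We may restrict to the component of $S_1$ containing $0$, on which therefore $\lambda(X_H)=H$.

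The Liouville field $Y$, defined by $\omega(Y,\cdot)=\lambda$, satisfies $dH(Y)=H$. Hence its flow $Y^s$ is complete. In the chart $Y=x/2$ near $0$. So the formula
$$\Psi(x)=Y^s\big(\psi(e^{-s/2}x)\big)$$
does not depend on $s$ when $s$ is large. It defines a symplectic embedding of $\R^{2n}$ into $S_1$ with $H(\Psi(x))=|x|^2/2$. In particular, the ball of capacity $2\pi E$ embeds into $S_1\cap\{H<E\}$.

\medskip
\noindent{\em Step 2: the energy decreases.} Let $v$ be the field of Lemma~\ref{transport} for the family $G_\sigma$. At a given point of $S_\sigma$ we can write $v=X_{\Re f}$, where $f=\langle\xi,G_\sigma\rangle$ for some $\xi\in\C^m$. Since $dG_\sigma(v)=-\partial_\sigma G_\sigma$, Proposition~\ref{holomorphic} reads
$$dG_\sigma(X_H)=i(1-\sigma^2)\,dG_\sigma(v).$$
Together with (\ref{tame}) and Proposition~\ref{positive}, this gives
\begin{align*}
dH(v)&=-d(\Re f)(X_H)=-\Re\big\langle\xi,dG_\sigma(X_H)\big\rangle\\
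&=(1-\sigma^2)\Im\big\langle\xi,dG_\sigma(v)\big\rangle=(1-\sigma^2)\{\Re f,\Im f\}\ge0.
\end{align*}
Thus $H$ does not increase along the flow of $v$ as $\sigma$ decreases from $1$. The sublevel sets of $H$ are compact, so this flow exists for all $\sigma\in(0,1]$. We conclude that the ball of capacity $2\pi E$ embeds symplectically into $S_\sigma\cap\{H<E\}$ for every $\sigma\in(0,1]$.

\medskip
\noindent{\em Step 3: the limit $\sigma\to0$.} Put $\dot g=dg(X_H)$ and $F_*=(g,\dot g)$. We show that a rescaling of $G_\sigma$ converges to $F_*$. Let
$$m_\sigma=2\int_0^{\pi/2}t_\sigma(\alpha)\sin\alpha\,d\alpha,\qquad F_\sigma=\Big(\frac12\Re G_\sigma,\ -\frac1{m_\sigma}\Im G_\sigma\Big).$$
The zero set of $F_\sigma$ is $S_\sigma$. Take the integral (\ref{G}) over $(-\pi/2,\pi/2)$, where $t_\sigma\to0$ pointwise. By dominated convergence, the first component of $F_\sigma$ tends to $g$ in $C^1$ on compact sets. The second component equals
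$$\int_0^{\pi/2}\frac{g(\varphi^{t}z)-g(\varphi^{-t}z)}{2t}\bigg|_{t=t_\sigma(\alpha)}d\mu_\sigma(\alpha),\qquad d\mu_\sigma=\frac{2t_\sigma(\alpha)\sin\alpha}{m_\sigma}\,d\alpha.$$
Here $\mu_\sigma$ is a probability measure. The difference quotient is smooth in $(t,z)$ and equals $\dot g$ at $t=0$.

For $0<\delta<\pi/2$, the set $\{t_\sigma\ge\delta\}\subset(0,\pi/2)$ has length at most $\sigma\cot\delta$. Its $\mu_\sigma$-measure is thus at most $\pi\sigma\cot\delta/m_\sigma$. Now $t_\sigma(\alpha)/\sigma\to\tan\alpha$ and $\int_0^{\pi/2}\tan\alpha\sin\alpha\,d\alpha=\infty$, so Fatou's lemma gives $m_\sigma/\sigma\to\infty$. Hence the measure of this set tends to $0$. It follows that $F_\sigma\to F_*$ in $C^1$ on compact sets.

We have $\dot g_l=-\langle Ja_l,\nabla H\rangle$, and so
$$\{g_k,g_l\}=0,\qquad\{g_k,\dot g_l\}=-\langle D^2H\,Ja_k,Ja_l\rangle.$$
The second matrix is negative definite. Therefore the bracket matrix of $F_*$ is invertible everywhere.

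Consider the family $(1-s)F_\sigma+sF_*$, for $0\le s\le1$, on the compact set $\{H\le E+1\}$. When $\sigma$ is small, its bracket matrices have uniformly bounded inverses. The vector field of Lemma~\ref{transport} then tends to $0$ uniformly as $\sigma\to0$. For small $\sigma$, its flow changes $H$ by less than $1$ along every trajectory starting in $\{H<E\}$. So it carries the ball of Step 2 symplectically into
$$S_*\cap\{H<E+1\},\qquad\text{where }\ S_*=\{g=0,\ \dot g=0\}\subset C.$$

\medskip
\noindent{\em Step 4: projection.} The equation $\dot g(z)=0$ says that $z$ is a critical point of $H$ on the convex set $(z+C^\omega)\cap\Sigma^N$. By strict convexity, each such set contains at most one critical point. So $\varpi$ is injective on $S_*$. It pulls the reduced form back to $\omega|_{S_*}$, which is non-degenerate, and $\dim S_*=2n=\dim C/C^\omega$. Hence $\varpi|_{S_*}$ is a symplectic embedding. Composing it with the embedding of Step 3 proves the proposition.
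\end{proof}

\section{Consequences for special families of bodies}\label{special}

We begin with the bodies which satisfy $K=JK^\circ$, called symplectically self-polar. Berezovik and Karasev~\cite{BK} showed that the bound $\Vol(K)\ge2^n/n!$ for these bodies, in all dimensions, is equivalent to the symmetric Mahler conjecture. Since $\|J\|_K=1$, Theorem~\ref{main} shows that this volume is accounted for by a single ball.

\begin{corollary}
Every symplectically self-polar convex body contains a symplectic ball of every capacity less than $2$.
\end{corollary}

Berezovik~\cite{B} constructed self-polar polytopes in $\R^{2n}$ with $c_{EHZ}=2+1/n$. Their Gromov width therefore lies between $2$ and $2+1/n$. In particular, the least Gromov width of a self-polar body in $\R^{2n}$ is determined up to an error $1/n$.

Next we turn to polar products. Let $V\subset\R^{2d}$ be a non-zero symplectic subspace, and let $L$ be a Lagrangian subspace of $V^\omega$. Theorem~\ref{reduction} with $C=V\oplus L$ gives non-squeezing in every intermediate dimension.

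\begin{corollary}
For every symmetric convex body $T\subset\R^d$, the projection of $T\times T^\circ$ to $V$ along $V^\omega$ has Gromov width at least $4$.
\end{corollary}

For non-symmetric bodies we obtain a bound which depends on the asymmetry but not on the dimension.

\begin{corollary}\label{asym}
Let $K\subset\R^{2n}$ be a convex body with the origin in its interior, and suppose that $-K\subset sK$. Then
$$c^Z(K)\le\frac{(1+s)^2}2\,c_B(K).$$
\end{corollary}

\begin{proof}
Let $K_0=K\cap(-K)$. The symmetric body $K-K$ lies in $(1+s)K$, and hence in $(1+s)K_0$. By (\ref{upper}) and Theorem~\ref{main},
$$c^Z(K)\le\frac{(1+s)^2}{\|J\|_{K_0}}\le\frac{(1+s)^2}2\,c_B(K_0)\le\frac{(1+s)^2}2\,c_B(K).\qedhere$$
\end{proof}

Finally we return to (\ref{viterbo}). Corollary~\ref{two} gives it with $\gamma=2$ for symmetric bodies. For an arbitrary convex body, the Rogers--Shephard inequality $\Vol(K-K)\le4^{2n}\Vol(K)$ from~\cite{RS} yields
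$$c^Z(K)\le\frac1{\|J\|_{K-K}}\le\frac12\,c_B(K-K)\le8\,\big(n!\,\Vol(K)\big)^{1/n}.$$
These two volume bounds can also be obtained by combining~\cite{GO} with the Mahler inequality of~\cite{OA}. What Theorem~\ref{main} adds is the embedded ball behind them.

\end{document}
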